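\documentclass[11pt,reqno]{amsart}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\BM}{\mathbb M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ms}{\check M}
\newcommand{\Mp}{\hat M}
\newcommand{\nsf}{\mathsf n}
\newcommand{\vsf}{\mathsf v}
\newcommand{\wsf}{\mathsf w}
\newcommand{\asf}{\mathsf a}
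\newcommand{\Ssf}{\mathsf S}
\newcommand{\Fsf}{\mathsf F}
\newcommand{\Tsf}{\mathsf T}
\newcommand{\Ysf}{\mathsf Y}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfh}{\mathbf h}
\newcommand{\bff}{\mathbf f}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\title[Quantum cohomology of Higgs bundles and S-duality]{Quantum cohomology of moduli spaces of Higgs bundles and S-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove S-duality for the small equivariant quantum cohomology ring of moduli spaces of Higgs bundles, in every rank and every degree coprime to the rank. The quantum product converges on the upper half-plane, and $\SL_2(\BZ)$ identifies the rings attached to different degrees and $B$-fields. The modular weights are given by Deligne's splitting of the perverse filtration. This establishes a form of the genus 0 Enumerative mirror symmetry proposed by Nesterov, for $\GL_r$ and for the sector common to $\SL_r$ and $\PGL_r$.

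It follows that quantum cohomology is independent of the degree up to a modular transformation, and that fixed-domain Gromov--Witten invariants of the $\SL_r$ moduli space with tautological insertions are modular forms in every genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
According to Kapustin and Witten \cite{KW}, S-duality of four-dimensional Yang--Mills theory relates the $\sigma$-models of Langlands dual moduli spaces of Higgs bundles. Nesterov \cite{N1} turned this into precise conjectures about counts of genus 1 curves, which he called Enumerative mirror symmetry. In Gromov--Witten theory, these counts record the trace of one operator, the quantum multiplication by the theta divisor. In the further directions of \cite{N1}, he proposed that arbitrary genus 0 invariants should satisfy a duality of the same kind, and that mirror symmetry might hold for quantum cohomology rings.

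In this article we formulate and prove such a duality. It applies to the whole small quantum cohomology ring in the case of $\GL_r$, and to the tautological subring in the case of $\SL_r$ and $\PGL_r$.

\subsection{Enumerative mirror symmetry in genus 0}

\subsubsection{Moduli spaces}
Let $X$ be a smooth projective curve of genus $g\geq2$ with a point $o$. Let $r\geq 2$, and let $d$ be coprime to $r$. We write $\Ms(d)$ for the moduli space of stable traceless Higgs bundles of rank $r$ with determinant $\CO(do)$. Its dimension is $2\nsf$, where $\nsf=(r^2-1)(g-1)$. The group $\Gamma=\Jac(X)[r]$ acts on it, and $\Mp(d)=[\Ms(d)/\Gamma]$ is the $\PGL_r$ moduli space. The torus $T=\BC^*$ scales the Higgs field with weight $t$. We put
\[H(d):=H^*_T(\Ms(d),\BC),\]
with the Poincar\'e pairing defined by localisation. By \cite{Ma}, $H(d)^\Gamma$ is the subring generated by tautological classes. It is also the untwisted sector of the orbifold cohomology of $\Mp(d)$.

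\subsubsection{Quantum product}
Let $\Theta$ be the theta class. As in \cite{N1}, a curve in $\Ms(d)$ has an extended degree $(\wsf,\asf)\in\BZ\oplus\BZ_r$, where $\wsf$ is its $\Theta$-degree and $\wsf\equiv d\asf$ mod $r$. For $e\in\BZ$ we define $*_{e,\tau}$ by
\[
\int(\alpha_1*_{e,\tau}\alpha_2)\,\alpha_3=\sum_{\wsf\geq0}\exp\Bigl(\frac{2\pi i(\wsf\tau+\asf e)}{r}\Bigr)\langle\alpha_1,\alpha_2,\alpha_3\rangle_{0,3,\wsf}.
\]
A priori this is a formal series in $q=\exp(2\pi i\tau/r)$. The integer $e$ is the power of the gerbe of \cite{HT} used as a $B$-field, and $e=0$ gives the usual quantum product.

\subsubsection{Weights}
The Hitchin map defines a perverse filtration on $H(d)$. The relatively ample class $\Theta$ determines a canonical splitting of it, due to Deligne and recalled in Lemma \ref{deligne},
\[H(d)=\bigoplus_{k=0}^{2\nsf}H_k(d),\qquad 1\in H_0(d).\]
Elements of $H_k(d)$ are said to have \textit{weight} $k$, and $\wt$ is the corresponding grading operator.

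\subsubsection{Theorem}
For $\gamma=(\gamma_{ik})\in\SL_2(\BZ)$ we write $j=\gamma_{21}\tau+\gamma_{22}$.

\begin{thm}\label{main}
Let $d$ and $d'$ be coprime to $r$.
\begin{itemize}
\item[(a)] For $\alpha\in H(d)^\Gamma$, the operator $\alpha*_{e,\tau}$ on $H(d)$ converges on the whole upper half-plane.
\item[(b)] There is a $\BC[t]$-linear isometry $\varphi\colon H(d)^\Gamma\to H(d')^\Gamma$, preserving degrees, weights and the unit, with the following property. For every $\gamma\in\SL_2(\BZ)$ and all $e,e'$ such that $(d,e)=(d',e')\gamma$, the map
\[
j^{-\wt}\varphi\colon\bigl(H(d)^\Gamma,*_{e,\tau}\bigr)\longrightarrow\bigl(H(d')^\Gamma,*_{e',\gamma\tau}\bigr)
\]
is an isomorphism of rings. If $d\equiv d'$ mod $r$, then $\varphi$ is induced by the natural isomorphism $\Ms(d)\cong\Ms(d')$.
\item[(c)] If $\gamma$ lies in the principal congruence subgroup $\Gamma(r)$, this map extends to an isomorphism of modules $H(d)\to H(d')$.
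\end{itemize}
\end{thm}

\subsection{Consequences}
Suppose that $d$ and $e$ are both coprime to $r$. The transformation $\tau\mapsto-1/\tau$ exchanges the degree with the $B$-field, as in the Topological mirror symmetry of \cite{HT,GWZ}:
\[
\bigl(H^*_T(\Ms(d))^\Gamma,*_{e,\tau}\bigr)\cong\bigl(H^*_T(\Mp(-e)),*_{d,-1/\tau}\bigr).
\]
The $\GL_r$ moduli space is $(\Ms(d)\times\mathrm T^*\Jac(X))/\Gamma$, so its quantum cohomology is $H(d)^\Gamma\otimes H^*(\Jac(X))$. Hence, for the self-dual group $\GL_r$, Theorem \ref{main} concerns the entire ring. Choosing $\gamma$ diagonal modulo $r$, we obtain a version for rings of the quantum $\chi$-independence of \cite{N1}.

\begin{cor}
For any $d,d'$ coprime to $r$, there is $\gamma\in\SL_2(\BZ)$ such that the quantum cohomology ring of the moduli space of Higgs $\GL_r$-bundles of degree $d$ at $\tau$ is isomorphic to that of degree $d'$ at $\gamma\tau$.
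\end{cor}

Let $C$ be a fixed smooth marked curve. We write $\langle\alpha_1,\dots,\alpha_N\rangle_C(\tau)$ for the generating series of Gromov--Witten invariants of $\Ms(d)$ with domain $C$, weighted as above. These are the correlators of the topological $\sigma$-model.

\begin{cor}\label{allgenus}
Let $\alpha_i\in H(d)^\Gamma$ have weight $k_i$, and let $2g(C)-2+N>0$. Then $\langle\alpha_1,\dots,\alpha_N\rangle_C(\tau)$ is a holomorphic modular form for $\Gamma(r)$, with values in $\BC[t^{\pm1}]$, of weight
\[k_1+\dots+k_N+(g(C)-1)\dim\Ms(d).\]
\end{cor}

For $g(C)=1$, the insertion of the weight 2 component of $\Theta$ gives the derivative of the genus 1 Gromov--Witten series of \cite{N1}, together with a canonical constant term.

\subsection{Plan of the paper}
The ring $H(d)^\Gamma$ is not generated by divisors. We get around this by adding flags at points which move along $X$, so that the Chern roots of the universal bundle become divisors. The proof has three parts.

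The first part consists of Sections \ref{sec:par}--\ref{sec:div}. We express quantum multiplication by these divisors through wall-crossing, and prove its modular transformation law, Theorem \ref{divmod}.

The second part is Section \ref{sec:con}. We show that at the conifold point of a flop, the quantum cohomology acts on vanishing cycles through the quantum cohomology of the base of the flop, Theorem \ref{conifold}. This allows us to remove the flags.

The third part is Section \ref{sec:ms}. The divisor operators have poles at the conifold point, but Calogero--Moser Hamiltonians built from them do not. Their values generate the quantum cohomology ring.

\subsection{Relation to other work}
Some genus 1 invariants were computed in \cite{N2}. Jiang and Tseng \cite{JT} show that the quantum correction to multiplication by $\Theta$ is given by Steinberg correspondences, with undetermined coefficients, and give a conditional comparison with the $\PGL_r$ side. They also announce a formula for $\Theta*\Theta$ in rank 2 in terms of Eisenstein series of weight 4, which is consistent with Theorem \ref{main}. Independence of the ordinary cohomology ring from the degree is proved in \cite{dCMSZ}.

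The deformation argument for divisors follows \cite{BMO,MO}, and the resulting operators have the shape of the elliptic connection of \cite{CEE}. Moving flags, translations and generic residues come from Yun's global Springer theory \cite{Yun} and the work on $P=W$ \cite{MS,HMMS,MSY}. Section \ref{sec:con} rests on Iritani's Fourier transform \cite{Ir}, which was applied to master spaces in \cite{GYY}. The passage from Dunkl operators to Hamiltonians is due to \cite{EFMV}. The appearance of the Calogero--Moser system is expected from \cite{DW}.

\subsection{Further directions}
We do not treat the twisted sectors of $\Mp(d)$, or products of general non-invariant classes on $\Ms(d)$. The comparison between them, which would complete mirror symmetry for the pair $(\SL_r,\PGL_r)$, is not proved here. Nor do we treat big quantum cohomology, varying domains of higher genus, or degrees that are not coprime to $r$.

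\subsection{Notation and convention}
We work over $\BC$, and cohomology has complex coefficients. Curve classes are recorded by their degrees on tautological line bundles. We write $\Theta=\int_X(\mathrm c_1^2(E)/2-r\,\mathrm{ch}_2(E))$ for a universal bundle $E$. In Sections \ref{sec:perv} and \ref{sec:div}, perverse filtrations are centred at zero.

\section{Moduli spaces of parabolic Higgs bundles}\label{sec:par}

\subsection{Two moving points}
The difference map $X\times X\to\Jac(X)$ contracts the diagonal and has two-dimensional image. Hence there is a smooth connected projective curve $B$ with non-constant maps $x_1,x_2\colon B\to X$ whose graphs are disjoint. After passing to a finite cover of $B$, we choose line bundles $R_1,R_2$ on $B\times X$ with $R_i^r\cong\CO(x_i-o)$ on the fibres over $B$. All moduli spaces below are relative over $B$. We use two points because, for $r=2$ and one point, walls of the two types below coincide.

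For $1\leq i\leq2r$, put $x(i)=x_1$ if $i\leq r$, and $x(i)=x_2$ otherwise. Let
\[
\ft=\Bigl\{z\in\BC^{2r}\Bigm|\sum z_i=0\Bigr\},\quad\Lambda=\ft\cap\BZ^{2r},\quad\ft_0=\Bigl\{z\in\ft\Bigm|\sum_{i\leq r}z_i=0\Bigr\}.
\]
A \textit{wall} is an affine function $\ell=\bar\ell+n$ on $\ft$, where $n\in\BZ$ and
\begin{itemize}
\item $\bar\ell(a)=a_i-a_k$ with $i\neq k$ and $x(i)=x(k)$ (a \textit{root wall}), or
\item $\bar\ell(a)=\sum_{i\in I}a_i$, where $I$ contains exactly $r_1$ indices over each of the two points, $0<r_1<r$.
\end{itemize}
Each $\bar\ell$ maps $\Lambda$ onto $\BZ$. Two of them are proportional on $\ft_0$ only if they agree up to sign. The zero sets of the walls cut $\ft_\BR$ into chambers.

\begin{defn}
Let $a$ lie in a chamber $\fc$, and let $(\epsilon,\zeta)\in\BC\oplus\ft_0$. A \textit{parabolic $\epsilon$-connection} is an increasing family of rank $r$ bundles $E_s$, $s\in\BR$, with a compatible $\epsilon$-connection having logarithmic poles at $x_1,x_2$, such that
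\begin{itemize}
\item $E_{s+1}=E_s(x_1+x_2)$, and $E_s$ jumps by a line at $x(i)$ when $a_i+s$ passes through an integer $n$;
\item the residue acts on this line by $\zeta_i-\epsilon n$;
\item $\det E_s\cong\CO(\sum_i\lfloor a_i+s\rfloor x(i))$ with its trivial $\epsilon$-connection.
\end{itemize}
It is \textit{stable} if $\int_0^1\deg F_s\,ds<0$ for every non-zero proper invariant subbundle $F$.
\end{defn}

Stable objects form a smooth quasi-projective family $\CY_\fc\to B\times(\BC\oplus\ft_0)$ with symplectic fibres \cite{IIS,In}. The torus $T$ acts on $\BC\oplus\ft_0$ with weight $t$. Let $Y_\fc$ be the fibre over $(\epsilon,\zeta)=0$. It has a projective Hitchin map $\pi\colon Y_\fc\to\BA$ to a vector bundle over $B$, which does not depend on $\fc$.

For $\epsilon=0$ and general $\zeta$, every spectral curve is integral by the residue theorem. It has $2r$ smooth points $\tilde x_i$ over $x_1,x_2$, and $E_s$ is the direct image of $\CF(\sum\lfloor a_i+s\rfloor\tilde x_i)$ for a torsion-free sheaf $\CF$ of rank 1.

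\subsection{Wall-crossing}
Let $\fc,\fc'$ be adjacent chambers separated by a wall $\ell=\bar\ell+n$, with $\ell>0$ on $\fc$. We recall the usual description of the wall-crossing, see \cite{Th}. The two families agree outside the hyperplane
\[\fh_\ell=\{\bar\ell(\zeta)+n\epsilon=0\}.\]
They differ by an ordinary flop along a $\BP^{m-1}$-bundle $\mathrm{pr}\colon P\to Z$, where $Z$ is smooth over $B\times\fh_\ell$. In the fibres over $\fh_\ell$, it is a Mukai flop.

For a root wall, $P$ parametrises lines in a two-dimensional jump on which the residue is scalar, so $m=2$. For the other walls, $P$ parametrises extensions with a stable subobject of parabolic degree $-\ell(a)$ and a stable quotient. Here $\fh_\ell$ is the Fuchs relation for the subobject, and $m=2gr_1(r-r_1)$ by Riemann--Roch. In both cases $m$ is even.

Consider the divisor class
\[L_a=-\int_0^1\Bigl(\int_X\mathrm{ch}_2(E_s)\Bigr)ds.\]
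Divisor classes on different $\CY_\fc$ are identified by strict transform. Modulo $H^2_T(B)$, the class $L_a$ is an affine function of $a$, whose derivative in $a_i$ is minus the first Chern class of the $i$-th jump line. We fix an affine lift
\[L_a=L_0+y_a,\qquad a\in\ft,\]
and record a curve class $\beta$ by the affine function $a\mapsto L_a\cdot\beta$. By the description of $P$, a line in a fibre of $\mathrm{pr}$ has class $\ell$.

The fibres over $\epsilon=0$ and general $\zeta$ do not depend on $\fc$. Taking nearby cycles along a general line in $\ft_0$ identifies the complexes $R\pi_*\BC$ for all $\fc$. It therefore identifies all $H_T^*(Y_\fc)$ with one space $H$. For adjacent chambers, this identification is given by the graph of the flop.

On $Y_\fc$, let $i$ be the inclusion of $P$, and put
\[\iota=i_*\mathrm{pr}^*,\qquad\iota^\dagger=\mathrm{pr}_*i^*,\qquad\Omega_\ell=\iota\iota^\dagger\in\operatorname{End}H.\]
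The operator $\Omega_\ell$ is the specialisation of $[P\times_ZP]$ from a general point of $\fh_\ell$, where the other flops are isomorphisms. So it does not depend on the choice of $\fc$ along the wall.

Write $D_\fc$ for the cup product with a divisor $D$ on $Y_\fc$. Then
\begin{equation}\label{jump}
D_{\fc'}=D_\fc-t\,(D\cdot\ell)\,\Omega_\ell .
\end{equation}
Indeed, the two pullbacks of $D$ to the graph of the flop differ by $D\cdot\ell$ times the exceptional divisor. The flop takes $\iota$ to $(-1)^{m-1}$ times its counterpart, and $t$ is the class of $\fh_\ell$. Exchanging the two chambers shows that $\Omega_{-\ell}=\Omega_\ell$.

\subsection{Translations}
Let $\mu\in\Lambda$ and $k=\sum_{i\leq r}\mu_i$. Tensoring with $(R_1R_2^{-1})^k$ gives isomorphisms $\CY_\fc\to\CY_{\fc+\mu}$ over $\epsilon=0$. They define an action $\mu\mapsto\Tsf_\mu$ of $\Lambda$ on $H$, such that
\begin{equation}\label{transl}
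\Ad(\Tsf_\mu)(L_a)_\fc\equiv(L_{a+\mu})_{\fc+\mu}\bmod H^2_T(B),\qquad\Ad(\Tsf_\mu)\Omega_\ell=\Omega_{\ell-\bar\ell(\mu)}.
\end{equation}

\subsection{The space $\Ms(d)$}\label{vertex}
Let $\vsf\in\ft_0$ have coordinates $(1-\frac1r,-\frac1r,\dots,-\frac1r)$ over $x_1$, and zero over $x_2$. Since $d$ is coprime to $r$, only root walls pass through $d\vsf$. They form the arrangement of the Weyl group $W=S_r\times S_r$.

Let $\fc$ be a chamber with $d\vsf$ in its closure. Then $Y_\fc$ parametrises stable traceless pairs
\begin{equation}\label{pairs}
\phi\colon E\to E\otimes\omega_X(x_1+x_2),\qquad\det E\cong\CO(dx_1),
\end{equation}
with full flags at $x_1$ and $x_2$ which are lowered by the residues. By stability and Serre duality, the residue map from the moduli space of pairs to $[\mathfrak{sl}_r/\GL_r]^2$ is smooth. Thus $Y_\fc$ is a smooth pullback of the Springer resolution. Modulo $H^2_T(B)$ we have $L_{d\vsf}=\Theta/r$, and $L_a$ is $\pi$-ample for $a\in\fc$ close to $d\vsf$.

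Tensoring with $R_1^{-d}$ identifies the space of pairs with zero residues with $B\times\Ms(d)$. Pulling back to the flag bundle over it and pushing forward to $Y_\fc$, we get
\[\iota_d\colon H^*(B)\otimes H(d)\to H,\qquad\iota_d^\dagger\iota_d=(r!)^2 .\]
Relabelling the jumps, followed by a translation, defines an action of $W$ on $H$ fixing the point $d\vsf$. This is the Springer action. The reflection in a wall $\ell$ acts by $1+\Omega_\ell$, and the image of $\iota_d$ is the sign-isotypic part of $H$; see \cite[Chapter 3]{CG} and \cite[Lemma 4.3]{MSY}.

\section{Perverse filtration}\label{sec:perv}

\subsection{Deligne's splitting}
An operator on a space with a finite increasing filtration has \textit{order} at most $k$ if it raises the filtration by at most $k$. It then has a symbol of weight $k$ on the associated graded space.

\begin{lemma}[\cite{De}]\label{deligne}
Let $L$ be an operator of order at most $2$ on $H$. Assume that its symbol $\bfe$ is part of an $\mathfrak{sl}_2$-triple $(\bfe,\bfh,\bff)$, where $\bfh$ is the grading of $\Gr H$. Then there is a unique splitting $\sigma\colon\Gr H\to H$ such that
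\[[\bff,\sigma^{-1}L\sigma-\bfe]=0.\]
It is compatible with duality and with filtered maps intertwining the operators $L$. For fixed $\bfe$, it depends polynomially on $L$.
\end{lemma}

\textit{Proof.} For $k\geq1$, the map $\ad\bfe$ is injective on operators of weight $-k$. Its image in weight $2-k$ is complementary to $\ker\ad\bff$. So the components of $\sigma$ are uniquely determined one after another. The same fact, applied to the highest component of negative weight of an intertwiner, shows that this component vanishes. Compatibility with duality follows from uniqueness. \qed

\subsection{Variation of the splitting}
We equip $H$ with the perverse filtration of $\pi$. Divisors have order at most 2. The operators $\Omega_\ell$, $\Tsf_\mu$ and the classes in $H_T^*(B)$ have order at most 0. We denote the symbols of $\Omega_\ell$ and $\Tsf_\mu$ by $\bar\Omega_\ell$ and $\bar\Tsf_\mu$.

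\begin{lemma}\label{homotopy}
We have $\bar\Tsf_\mu^r=1$ on $\Gr H$ and $\bar\Tsf_\mu=1$ on $\Gr H^\Gamma$. Hence $\bar\Omega_{\ell+r}=\bar\Omega_\ell$ on $\Gr H$ and $\bar\Omega_{\ell+1}=\bar\Omega_\ell$ on $\Gr H^\Gamma$.
\end{lemma}

\textit{Proof.} Nearby cycles are perverse exact, so it is enough to consider the perverse cohomology sheaves for general $\zeta$. There $\Tsf_\mu$ tensors $\CF$ with a section of the relative Prym group. The Jacobian of an integral curve is connected, so the quotient of the Prym group by $\Gamma$ is connected. Locally on the base, our section is therefore an element of $\Gamma$ times a section of the neutral component. The latter acts trivially on perverse cohomology sheaves by \cite[Lemme 3.2.3]{LN}. The last claim follows from \eqref{transl}. \qed
\medskip

For $a$ in the closure of $\fc$, put $L(a)=(L_a)_\fc$. By \eqref{jump}, this is a well-defined continuous function on $\ft_\BR$. For $\mu\in r\Lambda$, the operators $L(a+\mu)$ and $L(a)$ have the same symbol of weight 2, by \eqref{transl} and Lemma \ref{homotopy}. Their difference is $y_\mu$ up to an operator of order at most 0. Therefore every $y_\xi$ has order at most 1, and all $L(a)$ have the same symbol $\bfe$.

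By the relative hard Lefschetz theorem, Lemma \ref{deligne} applies. Let $\sigma_a$ be the splitting attached to $L(a)$. It is continuous in $a$.

\begin{prop}\label{splitting}
There are commuting operators $x_\xi$ of weight $-1$ on $\Gr H$, linear in $\xi\in\ft$, such that the following holds.
\begin{itemize}
\item[(a)] $\sigma_a=\sigma_0\exp(-x_a)$.
\item[(b)] If $\ell(a)=0$, then $\sigma_a^{-1}\Omega_\ell\sigma_a=\bar\Omega_\ell$.
\item[(c)] After adding classes from $H^2_T(B)$ to the $y_\xi$, we have for $a\in\fc$
\[\sigma_a^{-1}(y_\xi)_\fc\,\sigma_a=[\bfe,x_\xi]+l(\xi,a)+w^\circ_\xi(a).\]
Here $l$ is bilinear with values in $H^2_T(B)$, and $w^\circ_\xi$ is an $r\Lambda$-periodic function of mean zero.
\end{itemize}
\end{prop}

\textit{Proof.} The weight 1 symbol of $y_\xi$ is independent of $\fc$ and commutes with $\bfe$. It therefore equals $[\bfe,x_\xi]$ for a unique $x_\xi\in\ker\ad\bff$ of weight $-1$. Write
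\[\sigma_a^{-1}L(a)\sigma_a=\bfe+V,\qquad\sigma_a^{-1}(y_\xi)_\fc\,\sigma_a=[\bfe,x_\xi]+w,\]
and let $V_k,w_k$ be the components of weight $-k$, $k\geq0$. The two operators commute, so
\[[\bfe,w]+[V,[\bfe,x_\xi]]+[V,w]=0 .\]
In weight 2, this says that $w_0$ commutes with $\bfe$, hence with $\bff$. Suppose that $w_0,\dots,w_{k-1}$ commute with $\bff$. Applying $\ad\bff$ to the component of weight $2-k$, we get $[\bff,[\bfe,w_k]]=[x_\xi,V_{k-1}]$. The right side lies in $\ker\ad\bff$. In weight $-k$, the map $\ad\bff\ad\bfe$ is invertible, and it acts on $\ker\ad\bff$ by $k$. By induction,
\begin{equation}\label{wk}
[\bff,w]=0,\qquad kw_k=[x_\xi,V_{k-1}]\quad(k\geq1).
\end{equation}
To first order in $\varepsilon$,
\[
\sigma_a^{-1}L(a+\varepsilon\xi)\sigma_a=\Ad(\exp(-\varepsilon x_\xi))\bigl(\bfe+V+\varepsilon(w+[x_\xi,V])\bigr).
\]
By uniqueness of the splitting, $\partial_\xi\sigma_a=-\sigma_ax_\xi$ and $\partial_\xi V=w+[x_\xi,V]$. The first equation implies that the $x_\xi$ commute, and gives (a). The second one, together with \eqref{wk}, gives
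\[\partial_\xi V_k=(k+1)w_k\qquad(k\geq0).\]

For $\mu\in r\Lambda$ we have $\sigma_{a+\mu}=\Tsf_\mu\sigma_a$. So $V$ is continuous, and periodic modulo $H^2_T(B)$. Hence $w$ is periodic of mean zero modulo $H^2_T(B)$. By \eqref{transl}, $w(a+\mu)-w(a)$ is a class in $H^2_T(B)$ which does not depend on $a$. This proves (c).

If $a$ lies in the facet of $\fc$ given by $\ell$, then $L_a|_P$ is pulled back from $Z$. So $\Omega_\ell$ commutes with $L(a)$, and (b) follows from Lemma \ref{deligne}. \qed

\section{Quantum multiplication by divisors}\label{sec:div}

\subsection{The formula}
Let $q^\beta$ denote the Novikov monomials.

\begin{prop}\label{divisor}
For $\xi\in\ft$, the quantum multiplication on $Y_\fc$ is
\begin{equation}\label{divformula}
y_\xi*=(y_\xi)_\fc+t\sum_{\ell>0\text{ on }\fc}\bar\ell(\xi)\frac{q^\ell}{1-q^\ell}\,\Omega_\ell .
\end{equation}
\end{prop}

\textit{Proof.} Restrict $\CY_\fc$ to a very general plane in $\BC\oplus\ft_0$, and call the result $\CY$. By the divisor equation, only classes $\beta$ with non-zero linear part contribute. We first find the rational curves in such classes away from the origin.

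If $\epsilon=0$, there are none. Indeed, the jump lines are fibres of $\CF$ at smooth points of an integral curve, so the $y_\xi$ are numerically trivial on Hitchin fibres.

If $\epsilon\neq0$, the semisimplified monodromy is constant along a compact curve, because the character variety is affine. Outside the hyperplanes $\fh_\ell$, the monodromy is irreducible and the local monodromies have distinct eigenvalues. It then determines the parabolic connection, so there are no curves. Suppose that we are on exactly one $\fh_\ell$, with $\ell>0$ on $\fc$. For a root wall, the only freedom is an invariant line in a two-dimensional generalised eigenspace. For the other walls, it is an extension between two fixed irreducible connections. In both cases the curve lies in a fibre of $P\to Z$.

The closure of $P\times_ZP$ in $\CY\times\CY$ is proper over each factor. This holds for a chamber adjacent to the wall, and is preserved by flops. Together with properness of $\pi$, it shows that the evaluation maps on $\overline M_{0,2}(\CY,\beta)$ are proper.

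The pushforward of the virtual class to $\CY\times\CY$ is a cycle of dimension $\dim Y_\fc+1$. Pairs of points joined by a rational chain form an isotropic subset in the square of a symplectic variety. So the part of the support lying over the origin has dimension at most $\dim Y_\fc$, and the cycle can be computed away from the origin. It vanishes unless $\beta=k\ell$. In that case, it is $\frac1k$ times the closure of $P\times_ZP$, by the multiple cover formula for ordinary flops \cite{LLW}; the sign $(-1)^{m(k-1)}$ there is trivial, since $m$ is even. Its restriction to the origin is $t\Omega_\ell/k$, and the divisor equation gives \eqref{divformula}. \qed

\subsection{S-duality for divisors}
We substitute
\[q^\beta=\exp\bigl(2\pi i\,(\tau L_0+y_z)\cdot\beta\bigr),\qquad z=a\tau+b,\quad a,b\in\ft_\BR .\]
By Proposition \ref{splitting} and Lemma \ref{homotopy}, the $\Omega_\ell$ grow polynomially. So \eqref{divformula} converges to a meromorphic function of $z\in\ft$ and $\tau$ in the upper half-plane. It is independent of $\fc$, by \eqref{jump} and the identity $\frac{q}{1-q}+\frac{q^{-1}}{1-q^{-1}}=-1$. We put
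\[\Ysf_\xi(z,\tau)=\sigma_0^{-1}(y_\xi*)\sigma_0 .\]

\begin{thm}\label{divmod}
Let $\gamma\in\SL_2(\BZ)$ and $c=\gamma_{21}$. On $\Gr H^\Gamma$ we have
\[
\Ysf_\xi(z/j,\gamma\tau)=\Ad\bigl(j^{-\bfh}\exp(cx_z/j)\bigr)\bigl(j\,\Ysf_\xi(z,\tau)-c\,l(\xi,z)\bigr).
\]
If $\gamma\in\Gamma(r)$, this holds on $\Gr H$.
\end{thm}

\textit{Proof.} Consider the non-holomorphic function
\[\widehat\Ysf(z,\tau)=\sigma_a^{-1}(y_\xi*)\sigma_a-l(\xi,a)=\Ad(\exp x_a)\Ysf_\xi(z,\tau)-l(\xi,a).\]
It is locally integrable in $z$, and periodic under $r\Lambda\tau+r\Lambda$ by Proposition \ref{splitting}. Averaging over $b$ kills the sum in \eqref{divformula}. Hence the mean of $\widehat\Ysf$ is $[\bfe,x_\xi]$, which has weight 1. It follows that
\[\delta(z)=j^{-1}\Ad(j^{\bfh})\widehat\Ysf(z/j,\gamma\tau)-\widehat\Ysf(z,\tau)\]
is periodic of mean zero. If $z/j=a'\gamma\tau+b'$ with $a',b'$ real, then $a'=ja-cz$. So $\Ad(\exp(-x_a))\delta$ is meromorphic, and the theorem is equivalent to $\delta=0$.

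The poles of $\Ysf_\xi$ are simple and lie on the hyperplanes $\bar\ell(z)+n\tau+k=0$. On such a hyperplane, $\bar\ell(a)+n=0$. By Proposition \ref{splitting}(b), the polar part of $\widehat\Ysf$ there is
\[-\frac{t}{2\pi i}\cdot\frac{\bar\ell(\xi)\,\bar\Omega_{\bar\ell+n}}{\bar\ell(z)+n\tau+k}.\]
The first term of $\delta$ has the same polar part with $\bar\Omega_{\bar\ell+n'}$ in place of $\bar\Omega_{\bar\ell+n}$, where $(n,k)=(n',k')\gamma$. These agree by Lemma \ref{homotopy}. So $\Ad(\exp(-x_a))\delta$ is holomorphic.

Since $x_a$ lowers weights, the highest non-zero weight component of $\delta$ would be holomorphic, periodic and of mean zero. This is impossible. \qed

\section{Quantum cohomology at the conifold point}\label{sec:con}

\subsection{Forgetting flags}
Let $Y_0=Y_\fc$ be as in Section \ref{vertex}. We forget the subspaces of the two flags one at a time, starting from the largest, and always require that the residues lower the remaining flags. This gives symplectic families $Y_0,Y_1,\dots,Y_{2r-2}=B\times\Ms(d)$ over $B$.

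Consider one step, $Y=Y_k$ and $Z=Y_{k+1}$. The flags of $Z$ have a graded piece $V$ of rank $m\geq2$, and those of $Y$ refine it by a line. Let $h$ be minus the first Chern class of this line. We have $P=\BP(V)\subset Y$, and maps $\iota,\iota^\dagger$ as before, with $\iota^\dagger\iota=(-1)^{m-1}m$. Hence
\[\Pi=(-1)^{m-1}\iota\iota^\dagger/m\]
is a projector onto the image of $\iota$.

We write Novikov monomials of $Y$ as $p^nq^\beta$. Here $n$ is the degree on $h$, and $\beta$ records the degrees on the tautological line bundles of $Z$. Let $\mathrm{sp}$ be the substitution
\begin{equation}\label{sp}
p^nq^\beta\longmapsto(-1)^{mn+\mathrm c_1(V)\cdot\beta}q^\beta .
\end{equation}
The exponent of $-1$ is the degree of the relative tangent bundle of $P\to Z$.

We fix $\wsf_0$, and work in this section modulo monomials of $\Theta$-degree greater than $\wsf_0$. We call $Y$ \textit{tame} if, for every tautological divisor $D$, the operator $D*{}-D\cup{}$ is divisible by $t$ and is supported on finitely many rays of curve classes. By Proposition \ref{divisor}, this holds on $Y_0$ for $D=y_\xi$. For $D=L_0$, the only additional classes have zero linear part and form one ray. Their contributions are divisible by $t$ because $Y_0$ is symplectic over $B$ \cite{BMO}. So $Y_0$ is tame.

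\begin{thm}\label{conifold}
Assume that $Y$ is tame. Let $U$ be an operator of quantum multiplication on $H^*_T(Y)$ whose coefficient at each $q^\beta$ is a Laurent polynomial in $p$. Then
\[\mathrm{sp}(U)\circ\iota=\iota\circ U_Z\]
for an operator of quantum multiplication $U_Z$ on $H_T^*(Z)$. Moreover, $Z$ is tame.
\end{thm}

The proof occupies the rest of the section.

\subsection{The master space}
Let $\CP$ parametrise stable pairs \eqref{pairs} with flags of the type of $Z$, preserved by the residues, such that the residues vanish on all graded pieces other than $V$. Let $\mathcal W\to\CP$ parametrise $u_+\in V$ and $u_-\in V^\vee$ such that the residue on $V$ is the traceless part of $u_+\otimes u_-$. The torus $T$ scales $u_-$, and a second torus, with parameter $\lambda$, scales $u_\pm$ with weights $\pm1$.

Consider the master space $\BM=(\mathcal W\times\BP^1)/\!\!/\BC^*$. It is projective over $\CP$, and smooth because the residue map is smooth. The second torus has three fixed loci: the divisors $F_\pm=\{u_\pm\neq0\}/\BC^*$, and $Z=\{u_\pm=0\}$. The normal bundle of $Z$ is $N_+\oplus N_-$, with Chern roots $\lambda+v_i$ and $t-\lambda-v_i$, where the $v_i$ are the Chern roots of $V$.

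The function $u_-(u_+)$ on $F_+$ is smooth of weight $t$, with zero fibre $Y$. So restriction identifies the equivariant quantum cohomology of $F_+$ with that of $Y$. Let $\kappa\colon H^*_{T\times\BC^*}(\BM)\to H_T^*(Y)$ be the Kirwan map of the quotient $F_+$. It is surjective, and $\kappa(\lambda)=h$.

We use two kinds of classes on $\BM$.
\begin{itemize}
\item The pushforward of $\alpha\in H_T^*(Z)$ from the closure of $N_+$ restricts to $\pm\alpha\lambda^m+\dots$ on $Z$. We call these \textit{cell classes}.
\item Pushforwards from the closure of $N_-$ lie in $\ker\kappa$, and restrict to all multiples of $e(N_+)$. So every class on $Y$ has a lift whose restriction to $Z$ has degree less than $m$ in $\lambda$. We call it a \textit{reduced lift}; compare the degree bounds in \cite{AO}.
\end{itemize}

Novikov monomials of $\BM$ are $Q_+^aQ_-^bq^\beta$, where $a,b$ are the degrees on $F_\pm$. On rational curves $\mathrm c_1(\BM)=F_++F_-$, so $Q_\pm$ have cohomological degree 2 and $q^\beta$ has degree 0. The \textit{level} of a monomial is the degree of $\beta$ on a fixed ample class of $\CP$. We may work modulo monomials of large level. The divisors $F_\pm$ are semiample over $\CP$, so the exponents $a,b$ are then bounded below, and they are non-negative in level 0. We invert $Q_\pm$.

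\subsection{Fourier transform}
Let $\Ssf(\theta)=1+O(1/\hbar)$ be the fundamental solution of the big quantum connection, so that $\hbar\partial_\eta\Ssf=\Ssf\circ(\eta*_\theta)$. The Givental cone is ruled by the spaces of vectors $\Ssf(\theta)\eta$ with $\eta$ polynomial in $\hbar$. We write $\Ssf_Y=\Ssf_Y(0)$. We use three results from \cite{Ir}.

(1) The shift operator $\hat p$ attached to $Z$ preserves these spaces for $\BM$ \cite[Section 2.7]{Ir}. For $n\geq0$,
\[
(\hat p^{-n}f)|_Z=f|_Z(\lambda+n\hbar)\prod_i\frac{\prod_{k=0}^{n-1}(t-\lambda-v_i-k\hbar)}{\prod_{k=1}^{n}(\lambda+v_i+k\hbar)} .
\]
The analogous formulas on $F_+$ and $F_-$ carry the Novikov factors $Q_+^{-n}$ and $Q_-^{n}$.

(2) The transform $\Fsf(f)=\sum_{n\in\BZ}p^n\kappa(\hat p^{-n}f)$ maps the cone of $\BM$ to the cone of the fixed divisor $F_+$ \cite[Theorem 1.13]{Ir}. Thus
\[\Fsf(\Ssf_\BM(\theta)\eta)=\Ssf_Y(\theta_Y)\Psi(\eta),\]
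where $\theta_Y$ depends only on $\theta$, and $\Psi(\eta)$ is polynomial in $\hbar$.

(3) Put $\nu=mt/\hbar$. Define $\Delta=1+O(1/\lambda)$ by Stirling's expansion
\[\prod_i\frac{\Gamma((\lambda+v_i-t)/\hbar)}{\Gamma(1+(\lambda+v_i)/\hbar)}\sim(\lambda/\hbar)^{-m-\nu}\Delta .\]
By localisation and quantum Riemann--Roch (\cite{CoG}, \cite[Section 4.2]{Ir}),
\[\Delta\cdot(\Ssf_\BM(\theta)\eta)|_Z=\Ssf_Z(\theta_Z)\rho(\eta).\]
Here $\theta_Z$ and $\rho(\eta)$ are Laurent series in $1/\lambda$, the coefficients of $\rho(\eta)$ are polynomial in $\hbar$, and the Novikov variables of $Z$ are $(-1)^{\mathrm c_1(V)\cdot\beta}q^\beta$.

These results are stated for projective varieties. Their proofs use only shift operators, virtual localisation and quantum Riemann--Roch. They apply $T$-equivariantly to $\BM$, which is projective over a vector bundle on $B$ with positive $T$-weights.

\subsection{Expansions at the conifold point}
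Put $p=(-1)^m\exp(-s)$. The symbol $\approx$ denotes the asymptotic expansion as $s\to0^+$, in powers of $s$ and $\log s$, of each coefficient in $1/\hbar$, $Q_\pm$ and $q$. An expansion is \textit{simple} if it has the form $s^\nu A+A'$ with Laurent series $A,A'$ in $s$. These series are then unique.

\begin{lemma}\label{mellin}
Let $f=\Ssf_\BM(\theta)\eta$ and $K=f|_Z$, and write $\Delta K=\sum_kK_k\lambda^k$. At each monomial in $Q_\pm$ and $q$, and for $n\gg0$, the coefficient of $p^n$ in $\Fsf(f)$ is
\begin{equation}\label{largen}
t\,i_*\left(K(h+n\hbar)\prod_i\frac{\prod_{k=1}^{n-1}(t-h-v_i-k\hbar)}{\prod_{k=1}^{n}(h+v_i+k\hbar)}\right).
\end{equation}
Up to a power series in $s$,
\begin{equation}\label{singular}
\exp(-sh/\hbar)\Fsf(f)\approx(-1)^mt\,s^\nu\sum_k\Gamma(k+1-m-\nu)\,\hbar^{k-m}s^{m-1-k}\,\tilde\iota(K_k),
\end{equation}
where $\tilde\iota=\iota+O(t/\hbar)$ does not depend on $f$ or on the Novikov variables.
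\end{lemma}

\textit{Proof.} For $n\gg0$, the given coefficient of $\hat p^{-n}f$ vanishes on $F_-$. The space $\BM\setminus F_+$ is the union of a line bundle over $F_-$ and the closed cell $N_+$. So the coefficient is there a pushforward from $N_+$, of its restriction to $Z$ divided by $e(N_-)$. Applying $\kappa$ gives \eqref{largen}.

By localisation, $K$ is rational in $\lambda$. By Stirling's formula, the product of \eqref{largen} with $p^n$ has the expansion
\[
(-1)^mt\exp(-sn)\,i_*\Bigl(\widehat\Gamma\sum_kK_k\,\hbar^{k-m}(n+h/\hbar)^{k-m-\nu}\Bigr)
\]
as $n\to\infty$, where $\widehat\Gamma=\prod_i\Gamma(1+(h+v_i)/\hbar)/\Gamma(1+(h+v_i-t)/\hbar)$. We put $\tilde\iota(\alpha)=i_*(\widehat\Gamma\,\mathrm{pr}^*\alpha)$. It remains to use Lerch's formula: the sum $\sum_{n\geq1}\exp(-s(n+x))(n+x)^{-\mu}$ differs from $\Gamma(1-\mu)s^{\mu-1}$ by a function holomorphic at $s=0$. \qed
\medskip

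The same support argument shows that $\Fsf$ preserves lower bounds on the exponents of $Q_\pm$. In level 0, for $\theta=0$ and modulo $Q_\pm$, formula \eqref{largen} holds for all $n\geq1$, and the only other term is $\kappa(\eta)$. The product in \eqref{largen} is $O(\hbar^{-m})$. So in this situation
\begin{equation}\label{initial}
\Fsf(\Ssf_\BM1)=1+O(\hbar^{-2}),\qquad\Fsf(\Ssf_\BM\eta)=\kappa(\eta)+O(\hbar^{-1})\ \text{ for a reduced lift }\eta .
\end{equation}

\begin{lemma}\label{frobenius}
We have $\exp(-sh/\hbar)\Ssf_Y=\Ssf^\infty s^{\nu\Pi}G(s)$. Here $\Ssf^\infty=1+O(t/\hbar)$ does not depend on $s$, and $G(s)=1+O(s/\hbar)$ is a power series in $s$. Moreover:
\begin{itemize}
\item[(a)] $\Pi G(s)1=O(s^{m-1})$.
\item[(b)] If $\psi$ is homogeneous and polynomial in $\hbar$, and $\exp(-sh/\hbar)\Ssf_Y\psi\approx s^\nu A+A'$ is simple, then $\psi\approx G^{-1}(\Ssf^\infty)^{-1}(A+A')$. In particular, the expansion of $\psi$ has no logarithms.
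\end{itemize}
\end{lemma}

\textit{Proof.} By the multiple cover formula, the level 0 part of $h*$ is $h-mt\Pi/(\exp(s)-1)$. By tameness, the other coefficients are Laurent polynomials in $p$ divisible by $t$. By the divisor equation, $\tilde\Ssf=\exp(-sh/\hbar)\Ssf_Y$ satisfies
\[\hbar\partial_s\tilde\Ssf=\tilde\Ssf\Bigl(\frac{mt\Pi}{s}+\sum_{k\geq0}C_ks^k\Bigr),\]
where the $C_k$ have cohomological degree 2. The coefficients of $G$ are determined by $k\hbar G_k-mt[G_k,\Pi]=\sum_iG_iC_{k-1-i}$. Modulo $t$, and also modulo $1/\hbar$, we have $\tilde\Ssf=G$. This gives the first claim.

Each $G_k$ is a combination of words in $\Pi$ and at most $k$ of the $C_i$. Since $\Pi$ kills classes of degree less than $2(m-1)$, we get (a).

In (b), we have $\psi\approx s^\nu A_1+A_0+s^{-\nu}A_{-1}$ with Laurent series $A_i$. Each Novikov coefficient of $\psi$ involves finitely many powers of $\hbar$, so it has bounded degree in $\log s$. This forces $A_{\pm1}=0$. Setting $\log s=0$ gives the formula. \qed

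\subsection{Choice of a point on the cone}

\begin{lemma}\label{normal}
There is a vector $f=\Ssf_\BM(\theta)\eta_0$ of degree $0$, with $\theta=0$ and $\eta_0=1$ in level $0$, such that
\[\Fsf(f)=\exp(\theta_0/\hbar)\,\Ssf_Y1 .\]
Here $\theta_0$ is a scalar, linear in $Q_\pm$ and a Laurent polynomial in $p$. For this $\theta$, the series $\theta_Z$ has no positive powers of $\lambda$.
\end{lemma}

\textit{Proof.} Start with $f=\Ssf_\BM(0)1$. In level 0, the identity follows from (2), \eqref{initial} and homogeneity. The scalar $\theta_0$ is a Laurent polynomial, because \eqref{largen} has no component in $H^0$.

Order the monomials in $Q_\pm,q$ first by level and then by degree. Suppose that the identity holds at all monomials preceding a monomial $\fm$ of positive level. We correct it at $\fm$. By changing $\theta$ and $\eta_0$, we can add to $f$ any vector $\hbar^{-1}\fm\,\hat p^k\Ssf_\BM(0)\eta$ of degree 0, up to terms of higher level. Such a change affects only $\fm$ and later monomials.

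Let $K=f|_Z$. By \eqref{singular} and Lemma \ref{frobenius}(a), $K$ has no positive powers of $\lambda$ at the earlier monomials. By (3) and induction, the same holds for $\theta_Z$ and $\rho(\eta_0)$. Hence, if the coefficient $K_\fm$ has positive degree in $\lambda$, its leading coefficient is that of $(\theta_Z/\hbar+\rho(\eta_0))_\fm$, and lies in $\hbar^{-1}H_T^*(Z)[\hbar]$. Using cell classes multiplied by powers of $\lambda$, we can therefore arrange that $K_\fm$ has degree less than $m$ in $\lambda$.

Both sides of the desired identity lie on the cone of $Y$. So their difference at $\fm$ is $\hbar^{-1}\Ssf_Y^0\psi$, where $\Ssf^0_Y$ is the level 0 part of $\Ssf_Y$ and $\psi$ is polynomial in $\hbar$. Both sides have simple expansions. By Lemma \ref{frobenius}(b), the expansion of $\psi$ has no logarithms.

Let $\psi'$ be the top coefficient of $\psi$ in $\hbar$. The right side of the identity is $O(\hbar^{-2})$ at $\fm$, so $\psi'$ is the top coefficient of $\hbar\Fsf(f)_\fm$. By homogeneity, the top power of $\hbar$ in \eqref{largen} is
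\[(-1)^{m(n-1)}(n\hbar)^{-m}\,t\,\iota(K'(n\hbar)),\]
where $K'$ is the component of $K_\fm$ of lowest degree in $H_T^*(Z)$. Thus, for $n\gg0$, the coefficient of $\exp(-sn)$ in $\psi'$ is a rational function of $n$ which vanishes at infinity. If it were non-zero, the expansion of $\psi'$ would contain $\log s$. So $\psi'$ is a Laurent polynomial in $p$.

By \eqref{initial}, we can remove $\psi'$ using shifts of reduced lifts. This keeps the degree of $K_\fm$ less than $m$. Repeating, we reach $\psi=0$. By homogeneity, only finitely many monomials in each level need a correction. The claim about $\theta_Z$ was shown along the way. \qed

\subsection{Proof of Theorem \ref{conifold}}
We work at the point $\theta$ of Lemma \ref{normal}, and write $\theta_Z=\theta_\infty+O(1/\lambda)$. Using cell classes and induction on monomials, we can choose $\eta$ so that the terms of $\rho(\eta)$ of degree at least $m$ in $\lambda$ are prescribed arbitrarily.

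Suppose that $\rho(\eta)=\alpha\lambda^{m-1+k}+\dots$, where the dots stand for lower powers of $\lambda$. By \eqref{singular} and Lemma \ref{frobenius}(b), $\Psi(\eta)$ has no pole at $s=0$ if $k\leq0$. If $k\geq1$, then
\[
\Psi(\eta)\approx(-1)^mt\prod_{i=1}^{k-1}(i\hbar-mt)\cdot s^{-k}\,\mathsf I(\alpha)+O(s^{1-k}),
\]
where
\[\mathsf I=\Gamma(1-\nu)\exp(-\theta_0/\hbar)\,(\Ssf^\infty)^{-1}\,\tilde\iota\,\Ssf_Z(\theta_\infty)=\iota+O(1/\hbar),\]
and $\theta_0$ is evaluated at $s=0$. Take $k=1$ and $\alpha$ independent of $\hbar$. Since $\Psi(\eta)$ is polynomial in $\hbar$, we conclude that $\mathsf I=\iota$.

The coefficient of $1/\hbar$ in $\mathsf I(1)$ now shows that $\theta_\infty-\theta_0$ is divisible by $t$ and independent of $Q_\pm$. It has degree 2, so it is a scalar. Hence the product on $Z$ at $\theta_Z$ is the small quantum product up to $O(1/\lambda)$.

We set $\hbar=0$, and indicate this by a bar. Changing $\eta$ by a multiple of $\hbar$ if necessary, we obtain for $k\geq1$
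\begin{equation}\label{leading}
\bar\rho(\eta)=\alpha\lambda^{m-1+k}+\dots\ \Longrightarrow\ \bar\Psi(\eta)\approx(-1)^mt(-mt)^{k-1}s^{-k}\iota(\alpha)+O(s^{1-k}).
\end{equation}
On $\BM$, consider the product $\eta\circ\eta'=\eta*_\theta\eta'*_\theta\bar\eta_0^{-1}$. Differentiating (2) and (3) in $\theta$, and using $\Psi(\eta_0)=1$, we find
\[\bar\Psi(\eta\circ\eta')=\bar\Psi(\eta)*\bar\Psi(\eta'),\qquad\bar\rho(\eta\circ\eta')=\chi(\eta)*_{\theta_Z}\bar\rho(\eta')\]
for some Laurent series $\chi(\eta)$ in $1/\lambda$. By (1), the image of $\bar\Psi$ is stable under $p^{\pm1}$.

Let $\eta_i$ be reduced lifts of a homogeneous basis of $H^*_T(Y)$. By \eqref{initial}, the matrix of the vectors $\bar\Psi(\eta_i)$ is unipotent. So $U1=\sum c_i\bar\Psi(\eta_i)$, where the $c_i$ have Laurent expansions in $s$, with poles of order at most some $N$. We approximate $(1-\exp(-s))^Nc_i$ by polynomials in $p$. This gives a class $\eta$ with
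\[(1-\exp(-s))^N\,U1=\bar\Psi(\eta)+\sum_i\varepsilon_i\bar\Psi(\eta_i),\]
where the $\varepsilon_i$ vanish at $s=0$ to any order we like.

For $\alpha$ in a basis of $H_T^*(Z)$ containing 1, choose $\eta_\alpha$ with $\bar\rho(\eta_\alpha)=\alpha\lambda^{m+N}+\dots$. Multiply the last identity by $\bar\Psi(\eta_\alpha)$. If the $\varepsilon_i$ vanish to high enough order, \eqref{leading} gives
\[\bar\Psi(\eta\circ\eta_\alpha)\approx(-1)^mt(-mt)^Ns^{-1}\,U|_{s=0}\,\iota(\alpha)+O(1).\]
For $\alpha=1$, this and \eqref{leading} show that $\chi(\eta)=\chi_0\lambda^{-N}+\dots$ for some $\chi_0$. For general $\alpha$, they then give
\[(-mt)^N\,U|_{s=0}\,\iota(\alpha)=\iota(\chi_0*\alpha).\]
Thus $U|_{s=0}$ acts on the image of $\iota$ as quantum multiplication by its value on 1. Undoing the sign in (3) gives the first claim.

Finally, let $D$ be a tautological divisor of $Z$, regarded on $Y$. It has degree zero on the fibres of $P\to Z$, so the first claim applies to $U=D*$. The operator $U_Z-D\cup{}$ is divisible by $t$ and supported on finitely many rays. For degree reasons, $U_Z1-D$ is a scalar with the same properties. Subtracting it from $U_Z$ gives $D*$ on $Z$. So $Z$ is tame. \qed

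\section{Enumerative mirror symmetry}\label{sec:ms}

\subsection{Calogero--Moser Hamiltonians}
We consider the operators $y_\xi*$, $\xi\in\ft_0$, at the points
\[z=(d\tau+e)\vsf+u,\qquad u\in\ft_0\text{ close to }0 .\]
They are $W$-equivariant in $(\xi,u)$, up to a cocycle with values in $H^2_T(B)$. Since $W$ is finite, we can add constants to make them exactly equivariant. Let $y'_\xi*$ be the result. Modulo $t$, the class $-y'_\xi$ is the combination, with coefficients $\xi_i$, of the Chern classes of the graded lines of $E$ at $x_1$ and $x_2$.

Let $\varkappa$ be a $W$-invariant bilinear form on $\ft_0$ with values in $H^2_T(B)$. Summing over positive roots, we define commuting operators
\[A_\xi(u)=y'_\xi*{}+\varkappa(\xi,u)-\frac{t}{2\pi i}\sum_{\alpha>0}\frac{\alpha(\xi)}{\alpha(u)} .\]
For a homogeneous $f\in\operatorname{Sym}(\ft_0)^W$, let $P_f(u,A)$ be the corresponding Hamiltonian of the classical rational Calogero--Moser system with coupling $t/2\pi i$. It is a polynomial in $A$, $t$ and the $1/\alpha(u)$. It satisfies $P_f\equiv f(A)$ mod $t$, and $P_f(u/j,jA)=j^{\deg f}P_f(u,A)$.

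\begin{prop}\label{hamiltonians}
The operator $P_f(u,A(u))$ is holomorphic at $u=0$. Its value there preserves the image of $\iota_d$. The resulting operator $U^{d,e}_{f,\varkappa}(\tau)$ on $H^*(B)\otimes H(d)$ is, as a series in $q$, the multiplication $*_{e,\tau}$ by a $\Gamma$-invariant class.
\end{prop}

\textit{Proof.} The first claim is proved as in \cite{EFMV}. Let $s_\alpha$ be the reflections acting on $H$. By \eqref{divformula} and Section \ref{vertex}, the polar part of $A_\xi$ at $u=0$ is $-\frac{t}{2\pi i}\sum\alpha(\xi)s_\alpha/\alpha(u)$. For an $H$-valued germ $F$, put $(\hat s_\alpha F)(u)=s_\alpha F(s_\alpha u)$. The classical Dunkl operators
\[D_\xi=A_\xi+\frac{t}{2\pi i}\sum_{\alpha>0}\frac{\alpha(\xi)}{\alpha(u)}\hat s_\alpha\]
preserve holomorphic germs. The $A_\xi$ are equivariant, and commute with each other and with functions of $u$. Under these conditions the $D_\xi$ commute and $f(D)=P_f(u,A)$, see \cite[Section 2]{EFMV}. So $P_f(u,A(u))$ is holomorphic.

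For the remaining claims, we work modulo $\Theta$-degree greater than $\wsf_0$. The Novikov monomials of $\Theta$-degree zero are generated by the $\exp(2\pi i\alpha(u))$, and are the characters of a torus. In each $\Theta$-degree, $y_\xi*$ is a monomial times a rational function on this torus. We can write
\[P_f=\delta^{-N}\sum_Ic_I(u)\,(y*)^I,\qquad\delta=\prod_{\alpha>0}\bigl(1-\exp(2\pi i\alpha(u))\bigr),\]
with holomorphic germs $c_I$.

The condition that such a sum has no pole at $u=0$ is linear in the $c_I$, and is defined over the algebraic local ring of the torus. The analytic local ring is flat over it. So $P_f$ is a combination, with holomorphic coefficients, of pole-free sums $U_i$ with algebraic $c_I$. After multiplying by a function equal to 1 at $u=0$, each $U_i$ is an operator of quantum multiplication on $Y_0$ which is a finite sum of Novikov monomials.

We apply Theorem \ref{conifold} to the $U_i$ successively, $2r-2$ times. The product of the signs in \eqref{sp} is given by the relative tangent bundle of the full flag bundle. Modulo 2, its first Chern class is $(r-1)(\mathrm c_1(E_{x_1})+\mathrm c_1(E_{x_2}))$, which has even degree. So the total sign is trivial.

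Finally, at $u=0$ we have $\tau L_0+y_z=\tau L_{d\vsf}+ey_\vsf$. The degree of $L_{d\vsf}$ is $\wsf/r$. The degree of $y_\vsf$ is congruent modulo $\BZ$ to that of $\mathrm c_1(E_{x_1})/r$, which is $\asf/r$. So the product we obtain is $*_{e,\tau}$. All the operators involved commute with $\Gamma$. \qed

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Convergence}
Modulo $t$, the operators $U^{d,e}_{f,0}$ include the cup products with all characteristic classes of $\BP(E)$, pulled back along $x_1\colon B\to X$. The map $x_1^*$ is injective. By \cite{Ma}, the K\"unneth components of these classes generate $H^*(\Ms(d))^\Gamma$.

Choose monomials in the K\"unneth components of the $U^{d,e}_{f,0}$ whose values on 1 form a homogeneous basis of $H(d)^\Gamma$ modulo $t$. These values differ from a constant basis by a unitriangular matrix. By Proposition \ref{hamiltonians}, the matrix entries of every $\alpha*_{e,\tau}$ with $\alpha\in H(d)^\Gamma$ are then polynomials in those of the $U^{d,e}_{f,0}$. By \eqref{divformula}, the latter are power series in $q$ whose coefficients grow polynomially. This proves (a).

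It also shows two facts for each value of $\tau$. The K\"unneth components of $U^{d,e}_{f,\varkappa}(\tau)$ are quantum multiplications for every $\varkappa$. Those with $\varkappa=0$ generate the ring $(H(d)^\Gamma,*_{e,\tau})$.

\subsubsection{The map $\varphi$}
Transport the $W$-actions attached to $d$ and $d'$ to $\Gr H^\Gamma$, using $\sigma_{d\vsf}$ and $\sigma_{d'\vsf}$. By Proposition \ref{splitting}(b) and Lemma \ref{homotopy}, they coincide. Comparing sign-isotypic parts, we obtain an isomorphism
\[\tilde\varphi=\iota_{d'}^{-1}\sigma_{d'\vsf}\sigma_{d\vsf}^{-1}\iota_d\colon H^*(B)\otimes H(d)^\Gamma\to H^*(B)\otimes H(d')^\Gamma .\]
The map $\iota_d$ preserves the centred perverse filtrations, and intertwines $\Theta/r$ with $L(d\vsf)$ modulo $H_T^2(B)$. By Lemma \ref{deligne}, $\tilde\varphi$ is an isometry which preserves weights and commutes with $\bfe$.

We claim that $\tilde\varphi=\mathrm{id}\otimes\varphi$. For $\mu\in r\Lambda$ we have $\Tsf_\mu=\sigma_0\exp(-x_\mu)\sigma_0^{-1}$. So $\sigma_{d'\vsf}\sigma_{d\vsf}^{-1}$ is a rational power of a unipotent $\Tsf_\mu$, hence a polynomial in it. Therefore $\tilde\varphi$ is induced by a morphism of equivariant complexes $\BC_B\boxtimes\mathcal K_d\to\BC_B\boxtimes\mathcal K_{d'}$, where $\mathcal K_d$ is the direct image under the Hitchin map of $\Ms(d)$. Its component along $H^i(B)$ is a morphism $\mathcal K_d\to\mathcal K_{d'}[-i]$, which lowers the perverse filtration by $i$. Since $\tilde\varphi$ preserves weights, the components with $i>0$ act by zero. This proves the claim.

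The class $\varphi(1)$ is a scalar. We have $r^{\nsf}\int\bfe^{\nsf}1=\int\Theta^{\nsf}$. This is the degree of $\Theta$ on a smooth Hitchin fibre, divided by the equivariant Euler class of the Hitchin base. It is non-zero and independent of $d$. So $\varphi(1)^2=1$, and we change the sign of $\varphi$ if necessary.

Suppose that $d\equiv d'$ mod $r$. Then $\mu=(d'-d)\vsf$ lies in $\Lambda$, and $\sigma_{d'\vsf}\sigma_{d\vsf}^{-1}=\Tsf_\mu$ on $H^\Gamma$. Hence $\varphi$ is the natural isomorphism. In this case the two $W$-actions agree on all of $\Gr H$, so the construction of $\varphi$ extends to $H(d)$.

\subsubsection{The transformation law}
Let $(d,e)=(d',e')\gamma$. If $z=(d\tau+e)\vsf+u$, then
\[z/j=(d'\gamma\tau+e')\vsf+u/j,\qquad d'=jd-c(d\tau+e).\]
Let $A_\xi$ and $A'_\xi$ be the operators with $\varkappa=0$ attached to $(d,e,\tau)$ and $(d',e',\gamma\tau)$. We transport them to $\Gr H^\Gamma$ by $\sigma_{d\vsf}$ and $\sigma_{d'\vsf}$. Theorem \ref{divmod} becomes
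\[A'_\xi(u/j)=j\Ad\bigl(j^{-\bfh}\exp(cx_u/j)\bigr)\bigl(A_\xi(u)+\varkappa(\xi,u)\bigr),\]
where $\varkappa$ takes values in $H^2_T(B)$, is linear in $\xi$ and affine in $u$, and depends on $\tau$. The operators $A$, $A'$ and $x$ are $W$-equivariant, so $\varkappa$ is invariant. As $\ft_0^W=0$, it is an invariant bilinear form.

We apply $P_f$ and set $u=0$. With $\Phi=j^{-\wt}\varphi$, the result is
\[U^{d',e'}_{f,0}(\gamma\tau)=j^{\deg f}\,(\mathrm{id}\otimes\Phi)\,U^{d,e}_{f,\varkappa}(\tau)\,(\mathrm{id}\otimes\Phi)^{-1}.\]
The K\"unneth components of the left side generate the quantum ring for $(d',e',\gamma\tau)$. Hence $\Phi^{-1}(\alpha*_{e',\gamma\tau})\Phi$ is a quantum multiplication for every $\alpha\in H(d')^\Gamma$. Since $\Phi(1)=1$, it is the multiplication by $\Phi^{-1}\alpha$. This proves (b). For $\gamma\in\Gamma(r)$, the same identities hold on all of $H(d)$, which proves (c). \qed

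\subsection{Proof of Corollary \ref{allgenus}}
Degenerating $C$ to a rational nodal curve, we get
\[\langle\alpha_1,\dots,\alpha_N\rangle_C=\int\alpha_1*\dots*\alpha_N*\mathsf E^{*g(C)},\]
where $\mathsf E$ is the $\Gamma$-invariant class defined by $\int\mathsf E\,\alpha=\operatorname{str}_{H(d)}(\alpha*)$. Let $\gamma\in\Gamma(r)$. By Theorem \ref{main}, the map $j^{-\wt}$ intertwines the products at $\tau$ and $\gamma\tau$, and preserves the supertraces. It multiplies the pairing by $j^{-2\nsf}$. So it takes $\mathsf E(\tau)$ to $j^{-2\nsf}\mathsf E(\gamma\tau)$, and the series transforms with weight $\sum k_i+2\nsf\,g(C)-2\nsf$. Its Fourier coefficients grow polynomially, so it is holomorphic at all cusps. \qed

\end{document}
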